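\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\F}{{\bf F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}

\begin{document}

\title{Exponential sums on $\A^n$ and the growth of the gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Exponential sum, $l$-adic cohomology, \L ojasiewicz exponent}
\subjclass{Primary 11L07, 11T23, 14F20, 14G22}
\begin{abstract}
We extend Deligne's theorem on exponential sums to all polynomials of
degree $d$ whose gradient grows at least like $|x|^{\lambda-1}$, where
$\lambda\geq d/3$ and $\lambda>d/p$.  In every characteristic $p$, this
range of ratios $\lambda/d$ is the largest possible.
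\end{abstract}
\maketitle

\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$ and a nontrivial
character $\psi:\F_p\rightarrow{\bf C}^{\times}$.  A polynomial
$f\in\F_q[x_1,\ldots,x_n]$ of degree $d\geq1$ determines the sums
\begin{equation}
S_i(f)=\sum_{x\in\F_{q^i}^n}\psi({\rm Trace}_{\F_{q^i}/\F_p}f(x))
\end{equation}
and their generating function
\begin{equation}
L(\A^n,f;t)=\exp\biggl(\sum_{i=1}^{\infty}S_i(f)\frac{t^i}{i}\biggr).
\end{equation}
(The other nontrivial characters of $\F_q$ arise by rescaling $f$.)
Let $f^{(d)}$ be the leading form of $f$.  If its partial derivatives
have no common zero in $\PP^{n-1}$, then $L(\A^n,f;t)^{(-1)^{n+1}}$ is
a polynomial with $(d-1)^n$ reciprocal roots, each of absolute value
$q^{n/2}$.  This is due to Deligne \cite[Th\'eor\`eme 8.4]{DE1} when
$(p,d)=1$ and to Adolphson and Sperber \cite[Theorem 1.4]{AS1} in
general.

The hypothesis says that the gradient $\nabla f$ grows as fast as its
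degree permits.  We ask how slowly it may be allowed to grow.  By a
{\it valued extension\/} of a field $k$ we mean a field $K\supseteq k$
with a nonarchimedean absolute value that is trivial on $k$.  We give
$K^n$ the maximum norm.  For real $\lambda$, we say that
$f\in k[x_1,\ldots,x_n]$ {\it satisfies $(H_\lambda)$\/} if
\begin{equation}\label{loj}
|\nabla f(x)|\geq|x|^{\lambda-1}
\end{equation}
for all valued extensions $K$ and all $x\in K^n$ with $|x|>1$.  In
other words, the \L ojasiewicz exponent of $\nabla f$ at infinity is at
least $\lambda-1$.  (By quantifier elimination for algebraically closed
valued fields, it is enough to test $K=\bar{k}((u))$.)  Such a
polynomial has finitely many critical points, and the sum of their
Milnor numbers is
\[ M_f=\dim_k k[x_1,\ldots,x_n]/(\partial f/\partial x_1,\ldots,
\partial f/\partial x_n)\leq(d-1)^n. \]
Call $\lambda$ {\it admissible\/} if
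\[ \lambda\geq d/3\qquad\text{and}\qquad\lambda>d/p. \]
Let $\LL_\psi(f)$ be the $l$-adic Artin--Schreier sheaf of $f$, where
$l\neq p$.

\begin{theorem}\label{main}
Suppose $f$ satisfies $(H_\lambda)$ for an admissible $\lambda$.  Then
$H^i_c(\A^n_{\bar{\F}_q},\LL_\psi(f))$ vanishes for $i\neq n$, and for
$i=n$ it has dimension $M_f$ and is pure of weight $n$.  Thus
$L(\A^n,f;t)^{(-1)^{n+1}}$ is a polynomial with $M_f$ reciprocal roots,
each of absolute value $q^{n/2}$, and
\begin{equation}\label{est}
|S_i(f)|\leq M_f\,q^{ni/2}.
\end{equation}
\end{theorem}

The case $\lambda=d$ is \cite[Theorem 1.4]{AS1}.  For smaller $\lambda$
the leading form can have any singularities whatever.  In fact, for odd
$p$, roughly the top two thirds of the homogeneous components of $f$
can be prescribed at will.

\begin{corollary}\label{gen}
Let $f$ be any polynomial of degree $d$, and let $d'\leq d$ be an
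admissible integer prime to $p$.  The conclusions of Theorem~\ref{main}
hold for $f+g$ (over its field of definition) for all $g$ in a dense
open subset of the space of forms of degree $d'$.
\end{corollary}

For example, if $p\geq5$ and $f$ is any cubic, the Fourier transform of
$\LL_\psi(f)$ has generic rank equal to the degree of the map
$\nabla f$.

Over ${\bf C}$, condition $(H_1)$ corresponds to tameness in the sense
of Broughton \cite{BR}, and any $\lambda>0$ is enough to rule out
atypical behavior of the fibers of $f$ at infinity (see \cite{PA}).  One
might therefore expect that only the restriction $\lambda>d/p$,
suggested by $f=x^p-x$, is really needed.  This is not so, however large
$p$ is.

\begin{theorem}\label{sharp}
Let $p$ be any prime.\\
$(1)$ For every $\lambda<1$ there are an integer $n$ and a cubic
$F\in\F_p[x_1,\ldots,x_n]$ without critical points that satisfies
$(H_\lambda)$ and has $S_1(F)=q^{(n+1)/2}$ over every $\F_q$.\\
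$(2)$ For every $d\geq3$ and $\lambda<\lfloor d/3\rfloor-1$ there is an
integer $n$ such that, for all large powers $q$ of $p$, some
$f\in\F_q[x_1,\ldots,x_n]$ of degree $d$ satisfies $(H_\lambda)$ and has
$|S_1(f)|\geq\frac12q^{(n+1)/2}$.
\end{theorem}

Theorems \ref{main} and \ref{sharp}(1) and the example $x^p-x$ show that
{\it in characteristic $p$, the hypothesis $(H_{\rho d})$ implies
$(\ref{est})$ for all $f$ if and only if $\rho\geq1/3$ and $\rho>1/p$}.
Part (2) shows that the constant $1/3$ is not an effect of small degree.
For $p\geq5$ and an individual $d>3$ we do not find the exact critical
value of $\lambda$; we only place it between $\lfloor d/3\rfloor-1$ and
$d/3$.

There is also an estimate that requires no hypothesis on $f$.  Say that
$x\in K^n$ {\it specializes to\/} $z\in\PP^{n-1}(\bar{\F}_q)$ if $|x|>1$
and $(x_1:\cdots:x_n)$ reduces to $z$.  Call $z$ {\it good\/} if, for
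some admissible $\lambda$, inequality (\ref{loj}) holds for all $x$
specializing to $z$, in all valued extensions of $\bar{\F}_q$.  Let
$\Sigma_f$ be the Zariski closure of the set of points that are not
good.

\begin{theorem}\label{sing}
Let $s=\dim\Sigma_f$, with $s=-1$ if $\Sigma_f$ is empty.  Then
$H^i_c(\A^n_{\bar{\F}_q},\LL_\psi(f))=0$ for $i>n+s+1$, and
$|S_1(f)|\leq Cq^{(n+s+1)/2}$ with $C$ depending only on $n$ and $d$.
\end{theorem}

For $(p,d)=1$, Katz \cite{KA1} proved this estimate with the singular
locus of $f^{(d)}=0$ in place of $\Sigma_f$.  That locus contains
$\Sigma_f$, and it can have dimension $n-2$ when $\Sigma_f$ is empty.

Purity has been proved for polynomials that are commode and
nondegenerate for their Newton polyhedra \cite{AS0,DL}, by Garc\'{\i}a
\cite{GA} for certain $f$ whose leading form has weighted homogeneous
isolated singularities, and by Rojas-Le\'on \cite{RL1,RL2} for classes
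in which $f^{(d)}=0$ is smooth of degree divisible by $p$, has isolated
singularities, or has normal crossings.  The work closest to
Theorem~\ref{main} is \cite{AS2,AS3}.  There it is assumed that the
spectral sequence of the degree filtration on the Koszul complex of
$\nabla f$ is concentrated in total degree $n$ at the term $E_e$, where
$(1+p/(p-1)^2)(e-1)<d$.  The degree $M_f$ is then obtained
$p$-adically, and purity is conjectured.  This assumption implies
$(H_{d-e+1})$, since for large $m$ it expresses $x_i^m$, up to terms of
lower degree, as $\sum a_j\,\partial f/\partial x_j$ with
$\deg a_j\leq m-d+e$.  The converse fails.  For instance,
$x_1(x_3^2+1)+x_2x_3$ satisfies $(H_1)$ and has no critical point, but
$1$ is not a constant linear combination of its partial derivatives, as
$e\leq3$ would require.  On the other hand, for $p\geq5$ the stronger
hypothesis of \cite{AS2} is allowed to hold with $d-e+1<d/3$.  We do not
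treat that range, and Theorem~\ref{sharp} shows that the size of the
gradient alone does not control it.

Our method is to extend scalars to a nonarchimedean field and use
Berkovich's \'etale cohomology.  We show that the region $|x|>1$
contributes nothing, by cutting it into polydiscs on which $f$ is
essentially of degree at most two, or at most three when $\lambda=d/3$
(sections 3 and 5).  This imitates the familiar treatment of exponential
sums modulo prime powers.  Analytic \'etale sheaves were applied to
stationary phase by Ramero \cite{RA}, and restriction to small discs is
a basic tool of Abbes and Saito \cite{AB}.  The remaining region
$|x|\leq1$ is handled by theorems of Deligne and Laumon (section 4).

\section{Preliminaries}

We collect here what we need from \cite{BE1,BE2,BE3}.  Let $E$ be a
finite extension of ${\bf Q}_l$ containing the values of $\psi$, and let
$\Lambda$ be its residue field.  For a function $F$ on a scheme or
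analytic space of characteristic $p$, let $\LL(F)$ be the rank-one sheaf
of $\Lambda$-modules defined by $\psi$ and the covering $T^p-T=F$.

In sections 2--6, $K$ and $K'$ denote algebraically closed fields of
characteristic $p$, complete for a nontrivial nonarchimedean absolute
value.  The valuation ring of $K$ is $\OO_K$ and its residue field is
$\tilde{K}$.  We regard $\A^n_K$ also as an analytic space.  A {\it
geometric point\/} of a $K$-analytic space $X$ is an element of $X(K')$
for some extension $K'$ of $K$.  We write $B(x,r)$ for the closed
polydisc of radius $r$ about $x$ and put $B^n=B(0,1)$.  All analytic
spaces below are separated.

(a) The functors $R\varphi_!$ are compatible with composition, the
stalks of $R^i\varphi_!$ are the groups $H^i_c$ of the geometric fibers,
and the K\"unneth formula holds for $H^*_c$.  An open subset whose
complement is an analytic domain gives the usual long exact sequence for
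$H^*_c$.  On a compact space, $H^*_c=H^*$.  See \cite[\S\S5.1--5.3,
7.7]{BE1}.

(b) For constructible sheaves of $\Lambda$-modules on $K$-varieties,
$H^*_c$, $H^*$ and higher direct images commute with analytification.
Poincar\'e duality holds on open subsets of $\A^n_K$.  See
\cite[\S\S7.1, 7.3--7.5]{BE1}.

(c) Let $R\Psi$ denote the nearby cycles functor of schemes, for $\A^n$
or $\PP^n$ over $\OO_K$, and let ${\mathcal F}$ be a constructible
complex on the generic fiber.  Then
\[ H^*(B^n,{\mathcal F})=H^*(\A^n_{\tilde{K}},R\Psi{\mathcal F}) \]
\cite[\S\S4--5]{BE2}.  The stalk of $R\Psi{\mathcal F}$ at a closed
point $z$ is the cohomology of ${\mathcal F}$ on the open set of points
reducing to $z$ \cite[\S3]{BE3}.

\begin{lemma}\label{basic}
$(1)$ If $c\in K$ and $|F-G-c|<1$ everywhere on $X$, then
$\LL(F)\simeq\LL(G)$ on $X$.\\
$(2)$ If $F\in\OO_K[x_1,\ldots,x_n]$ has reduction $\tilde{F}$, then
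$H^*(B^n,\LL(F))=H^*(\A^n_{\tilde{K}},\LL(\tilde{F}))$.  In particular,
$R\Gamma(B^n,\Lambda)=\Lambda$.
\end{lemma}

{\it Proof}.  The equation $T^p-T=c$ has a root in $K$, and for
$|\epsilon|<1$ the equation $T^p-T=\epsilon$ has the root
$-\sum_{i\geq0}\epsilon^{p^i}$.  This gives (1).  Part (2) follows from
(c), because $\LL(F)$ is lisse on the smooth $\OO_K$-scheme $\A^n$.
\qed\medskip

Let $k$ be algebraically closed.  Call $g\in k[z_1,\ldots,z_m]$ {\it
strongly noncritical\/} if $0$ is not in the Zariski closure of
$\nabla g(k^m)$.  For $m=0$ there is no such polynomial.

\begin{lemma}\label{arc}
If $g$ is strongly noncritical, then $|\nabla g|\geq1$ at all points
over all valued extensions of $k$.  If it is not, there is
$z(u)\in k[u,u^{-1}]^m$ with $\nabla g(z(u))\in u\,k[u]^m$.
\end{lemma}

{\it Proof}.  In the first case there is a polynomial $Q$ over $k$ with
$Q(0)=1$ and $Q(\nabla g)=0$, which excludes $|\nabla g|<1$.  In the
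second, the closure of the graph of $\nabla g$ in $\PP^m\times\A^m$ has
a point over $0$.  Take a formal arc at this point whose generic point
lies on the graph.  It gives $z(u)\in k((u))^m$ with
$\nabla g(z(u))\in u\,k[[u]]^m$.  Now truncate $z(u)$ at a sufficiently
high order. \qed

\section{Cohomology of polydiscs}

The first lemma lets us pass from small polydiscs to a region that they
fill.

\begin{lemma}\label{avg}
Let $X$ be an analytic domain in $\A^n_K$, let $F\in K[x_1,\ldots,x_n]$,
and let $r(x)=|c|\,|x|^a$ with $c\in K^\times$, $a\in{\bf Q}$.  Assume
that $a=0$ or that $0<r(x)<|x|$ on $X$.  Suppose that for every
geometric point $x\in X(K')$ we have $B(x,r(x))\subseteq X_{K'}$ and
$H^*(B(x,r(x)),\LL(F))=0$.  Then $H^*_c(X,\LL(F))=0$.
\end{lemma}

{\it Proof}.  Consider the analytic domain
\[ W=\{(x,y)\in X\times X\mid |x-y|\leq r(x)\} \]
with its projections $\pi_1,\pi_2$ to $X$.  We have $r(x)=r(y)$ on $W$,
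so $W$ is symmetric.  Each projection is topologically proper, and its
geometric fibers are the polydiscs $B(x,r(x))$.  By (a) and
Lemma~\ref{basic}(2), the adjunction map
$\LL(F)\rightarrow R\pi_{2!}\pi_2^*\LL(F)$ is an isomorphism.  By (a)
and the hypothesis, $R\pi_{1!}\pi_2^*\LL(F)=0$.  Hence
$H^*_c(X,\LL(F))=H^*_c(W,\pi_2^*\LL(F))=0$. \qed\medskip

As a first application,
\begin{equation}\label{lin}
H^*(B^1,\LL(bh))=0\qquad\text{for $b\in K$, $|b|\geq1$,}
\end{equation}
where $h$ is the coordinate.  For $|b|=1$ this follows from
Lemma~\ref{basic}(2), and the general case then follows from
Lemma~\ref{avg} with $r=1/|b|$.

\begin{lemma}\label{dom}
Let $F=\sum_j(a_jh_j^2+b_jh_j)+P$ with $a_j,b_j\in K$ and
$P\in\OO_K[h_1,\ldots,h_n]$.  If $|b_i|>\max(1,|a_i|)$ for some $i$,
then $H^*(B^n,\LL(F))=0$.
\end{lemma}

{\it Proof}.  Replacing $h_i$ by $h_i'=h_i+(a_ih_i^2+P)/b_i$ is an
automorphism of $B^n$, since it reduces to the identity.  In the new
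coordinates, $F=b_ih_i'+\sum_{j\neq i}(a_jh_j^2+b_jh_j)$.  Apply
(\ref{lin}) and the K\"unneth formula. \qed\medskip

For $F\in K[h_1,\ldots,h_n]$, let $\|F\|_j$ be the largest absolute
value of a coefficient of a monomial of degree $j$.  Changes of
coordinates in ${\rm GL}_n(\OO_K)$ preserve $\|F\|_j$, $|h|$ and
$|\nabla F|$.  When $p$ is odd, the quadratic part of $F$ can be
diagonalized by such a change.  Put $\nu=\min(p,3)$.

\begin{lemma}\label{quad}
Suppose $\|F\|_j<1$ for $j\geq\nu$ and $|\nabla F(h)|>1$ for all
$h\in\OO_K^n$.  Then $H^*(B^n,\LL(F))=0$.
\end{lemma}

{\it Proof}.  Dropping the constant term and the terms of degree
$\geq\nu$ affects neither the sheaf nor the hypothesis.  So we may
assume $F=\sum(a_ih_i^2+b_ih_i)$, with all $a_i=0$ if $p=2$.  If
$|b_i|\leq\max(1,|a_i|)$, there is $h_i\in\OO_K$ with
$|2a_ih_i+b_i|\leq1$.  This cannot happen for every $i$, so
Lemma~\ref{dom} applies. \qed\medskip

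The case $\lambda=d/3$ requires us to keep the cubic terms.  For
$p\geq5$, consider the following assertion, which will be proved in
section 5.
\begin{quote}
$V(m)$: If $g$ is a strongly noncritical polynomial of degree $\leq3$
in $m$ variables over an algebraically closed field of characteristic
$p$, then $H^*_c(\A^m,\LL(g))=0$.
\end{quote}
Applied to $-g$, it also gives $H^*(\A^m,\LL(g))=0$, by duality.

\begin{lemma}\label{cub}
Let $p\geq5$.  Suppose $\|F\|_3\leq1$, $\|F\|_j<1$ for $j\geq4$, and
there is $\rho_0>1$ such that $|\nabla F(h)|\geq1$ for all $h\in K^n$
with $|h|<\rho_0$.  Assume that $V(m)$ holds for all $m<n$, and that
either $V(n)$ holds or $\|F\|_2>1$.  Then $H^*(B^n,\LL(F))=0$.
\end{lemma}

{\it Proof}.  We may assume that the terms of degrees one and two are
$\sum(a_ih_i^2+b_ih_i)$ and, by Lemma~\ref{dom}, that
$|b_i|\leq\max(1,|a_i|)$ for all $i$.  For each $i$ with $|a_i|>1$,
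complete the square; this translates $h_i$ by an element of $\OO_K$.
After renaming the variables and dropping a constant, we have
\[ F=\sum_{i=1}^{n-m}a_iy_i^2+P(y,z),\qquad z=(z_1,\ldots,z_m). \]
Here all $|a_i|\geq A$ for some $A>1$, the polynomial $P$ has
coefficients in $\OO_K$, and its reduction has degree $\leq3$.  If
$\|F\|_2>1$ then $m<n$, so $V(m)$ holds in all cases.  Put
$g(z)=P(0,z)$.

We claim that $\tilde{g}$ is strongly noncritical.  If not, lift the
Laurent polynomials given by Lemma~\ref{arc} to
$Z(u)\in\OO_K[u,u^{-1}]^m$.  The coefficients of $\nabla g(Z(u))$ lie in
$\OO_K$, and those of the nonpositive powers of $u$ have absolute value
$<1$.  Let $D\geq1$ bound the degree of $P$.  Evaluating at an element
$u\in K$ with $|u|<1$ and $|u|$ close to $1$, we obtain $Z\in K^m$ such
that, with $\rho=\max(1,|Z|)$,
\[ |\nabla g(Z)|<1,\qquad\rho<\rho_0,\qquad\rho^{2D}<A. \]
The polynomials $-(2a_i)^{-1}(\partial P/\partial y_i)(y,Z)$ in $y$ have
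coefficients of absolute value $\leq\rho^D/A<1$.  They define a
contraction of $\OO_K^{n-m}$, whose fixed point $Y$ satisfies
$|Y|\leq\rho^D/A$.  Then $\nabla_yF(Y,Z)=0$ and
\[ |\nabla_zF(Y,Z)-\nabla g(Z)|\leq\rho^D|Y|<1. \]
So $|\nabla F(Y,Z)|<1$, contrary to the hypothesis.  This proves the
claim, and $V(m)$ and Lemma~\ref{basic}(2) give $H^*(B^m,\LL(g))=0$.

Now split $B^n$ into the open set $U$ where $|y|<1$ and the analytic
domain $X$ where $|y|=1$.  On $U$ we have
$\LL(F)\simeq\LL(\sum a_iy_i^2+g(z))$ by Lemma~\ref{basic}(1), so
$H^*_c(U,\LL(F))=0$ by the K\"unneth formula.  Choose $c\in K$ with
$1/A<|c|<1$.  At each geometric point of $X$ some $|y_i|$ equals $1$, so
$|\nabla F|\geq A$ there.  Hence for each geometric point $x$ of $X$ the
polynomial $F(x+ch)$ satisfies the hypothesis of Lemma~\ref{quad}.
Lemma~\ref{avg} with $r=|c|$ gives $H^*_c(X,\LL(F))=0$, and the long
exact sequence finishes the proof. \qed\medskip

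These lemmas will be applied to the following polynomials.  Let
$k\subseteq K$ be a subfield on which the absolute value is trivial, let
$f\in k[x_1,\ldots,x_n]$ have degree $d$, and let $\tau\in K$,
$|\tau|\geq1$.  For $x\in K^n$ with $R=|x|>1$ and $c\in K^\times$ with
$\theta=|c|/R<1$, put $F(h)=\tau f(x+ch)$.  Then
\begin{equation}\label{coef}
\|F\|_j\leq|\tau|R^d\theta^j.
\end{equation}
If (\ref{loj}) holds at all points at distance $<R$ from $x$, then also
\begin{equation}\label{grad}
|\nabla F(h)|\geq|\tau|R^\lambda\theta\qquad\text{for $|h|<1/\theta$.}
\end{equation}
In particular, if $\lambda\geq d/3$, the choice
\begin{equation}\label{theta}
\theta=(|\tau|R^d)^{-1/3}
\end{equation}
gives $\|F\|_3\leq1$, $\|F\|_j<1$ for $j\geq4$, and $|\nabla F(h)|\geq1$
for $|h|<1/\theta$, as Lemma~\ref{cub} requires.

\section{Contribution of the critical points}

In this section $k$ is any algebraically closed field of characteristic
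$p$, $K$ is the completion of an algebraic closure of $k((u))$, and
$X_\infty$ is the open subset $|x|>1$ of $\A^n_K$.  We begin with a
known form of the principle of stationary phase, which we deduce from
\cite{DE3} and \cite{LA}.

\begin{lemma}\label{stat}
For $f\in k[x_1,\ldots,x_n]$, the complex $R\Psi\LL(f/u)$ on $\A^n_k$ is
supported on the critical locus of $f$.  Its stalk at an isolated
critical point with Milnor number $\mu$ has Euler characteristic
$(-1)^n\mu$.
\end{lemma}

{\it Proof}.  Let $v$ be the coordinate on $\A^1$.  By (\ref{lin}) and
Lemma~\ref{avg} with $r=|u|$, the groups $H^*_c$ of $\LL(-v/u)$ on an
open unit disc vanish.  Duality and (c) then give $R\Psi\LL(v/u)=0$.
Since $R\Psi$ commutes with smooth pullback, the first assertion
follows.

For the second, we may assume that the critical point is $0$ and that
$f(0)=0$.  Let ${\bf m}$ be the maximal ideal of the henselian local
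ring at $0$, and let $I$ be the ideal generated by the
$f_i=\partial f/\partial x_i$.  Choose $N$ with
${\bf m}^N\subseteq{\bf m}I^2$.  Any $g\equiv f\pmod{{\bf m}^N}$ is
obtained from $f$ by an automorphism of this ring (Tougeron's lemma).
Indeed, write $g-f=\sum e_{ij}f_if_j$ with $e_{ij}\in{\bf m}$.  For
$y_i=\sum_jw_{ij}f_j$, Taylor's formula gives
\[ f(x+y)-f(x)=\sum_{i,j}(w_{ij}+Q_{ij}(w))f_if_j, \]
where the polynomials $Q_{ij}$ have no terms of degree $<2$ in $w$.
Hensel's lemma solves $w_{ij}+Q_{ij}(w)=e_{ij}$ with
$w_{ij}\in{\bf m}$, and $x\mapsto x+y$ is then an automorphism.

We may thus replace $f$ by a general polynomial
$g\equiv f\pmod{{\bf m}^N}$ of degree $D>\max(N,\deg f)$.  The
hypersurface $g^{(D)}=0$ in $\PP^{n-1}$ is smooth.  Also $g$ has no
critical point other than $0$ on $g=0$, because
$g(x)=0$, $\nabla g(x)=0$ are $n+1$ independent conditions on $g$ for
each $x\neq0$.  Let $Y$ be the closure of the graph of $g$ in
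$\PP^n\times\A^1$.  Its divisor at infinity is
$Y_\infty=\{g^{(D)}=0\}\times\A^1$.  So $Y_\infty$ is smooth over
$\A^1$, and $Y$ is smooth over $\A^1$ at every point of the fiber $v=0$
other than the origin.  Put ${\mathcal F}=Rg_!\Lambda$.  Proper base
change for $Y$ and $Y_\infty$, together with the vanishing at smooth
points, gives
\[ R\Psi(\LL(g/u))_0=R\Psi({\mathcal F}\otimes\LL(v/u))_0,\qquad
R\Phi_g(\Lambda)_0=R\Phi_v({\mathcal F})_0, \]
where $R\Phi$ denotes vanishing cycles.  Laumon's formula for the rank
of the local Fourier transform \cite[\S2.3 and Th\'eor\`eme 2.4.3]{LA}
says that
\[ \chi\bigl(R\Psi({\mathcal F}\otimes\LL(v/u))_0\bigr)=
-{\rm dimtot}\,R\Phi_v({\mathcal F})_0, \]
where dimtot is the alternating sum of dimension plus Swan conductor.
(These integers are the same for coefficients in $\Lambda$ and in $E$.)
Deligne's Milnor formula \cite[Th\'eor\`eme 2.4]{DE3} says that
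${\rm dimtot}\,R\Phi_g(\Lambda)_0=(-1)^{n-1}\mu$.  The lemma follows.
\qed

\begin{proposition}\label{glob}
Suppose $f\in k[x_1,\ldots,x_n]$ has finitely many critical points and
$H^*_c(X_\infty,\LL(\tau f))=0$ for all $\tau\in K$ with $|\tau|\geq1$.
Then the natural map
\begin{equation}\label{forget}
H^i_c(\A^n_k,\LL(f))\rightarrow H^i(\A^n_k,\LL(f))
\end{equation}
is an isomorphism for all $i$.  Both sides vanish for $i\neq n$ and have
dimension $M_f$ for $i=n$.
\end{proposition}

{\it Proof}.  The complement of $X_\infty$ is $B^n$.  So for
$|\tau|\geq1$, facts (a), (b) and (c) give isomorphisms
\begin{equation}\label{iso}
H^i_c(\A^n_K,\LL(\tau f))\simeq H^i(B^n,\LL(\tau f))\simeq
H^i(\A^n_k,R\Psi\LL(\tau f)).
\end{equation}
We use three values of $\tau$.  Recall that the cohomology of a variety
does not change under an extension of algebraically closed fields.

For $\tau=1$, the last group is $H^i(\A^n_k,\LL(f))$, so the two sides
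of (\ref{forget}) have the same dimension.  The first isomorphism in
(\ref{iso}) factors through $H^i(\A^n_K,\LL(f))$, so (\ref{forget}) is
injective.  It is therefore bijective.  Since $\A^n$ is smooth and
affine, its source vanishes for $i<n$ and its target for $i>n$.

For $\tau=1+u$, the last group in (\ref{iso}) is again
$H^i(\A^n_k,\LL(f))$.  For $\tau=1/u$, the groups (\ref{iso}) have Euler
characteristic $(-1)^nM_f$ by Lemma~\ref{stat}.  Both $1+u$ and $1/u$
are transcendental over $k$, so in both cases the first group in
(\ref{iso}) is the cohomology of the geometric generic member of the
family $\LL(\tau f)$.  Hence $\dim H^n(\A^n_k,\LL(f))=M_f$. \qed

\section{Cubic polynomials}

\begin{proposition}\label{V}
If $p\geq5$, then $V(n)$ holds for all $n$.
\end{proposition}

{\it Proof}.  We use induction on $n$, the case $n=0$ being vacuous.
Let $g\in k[x_1,\ldots,x_n]$ be strongly noncritical of degree $\leq3$,
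with cubic part $g^{(3)}$.  The Hessian matrix of $g^{(3)}$ depends
linearly on $x$.

Suppose first that this linear map is injective.  Then, over any valued
extension of $k$, the largest entry of the Hessian matrix of $g$ at $x$
has absolute value $|x|$ whenever $|x|>1$.  By Lemma~\ref{arc}, $g$
satisfies $(H_1)$.  Let $|\tau|\geq1$, let $x$ be a geometric point of
$X_\infty$, and let $F(h)=\tau g(x+ch)$ with $|c|=|\tau|^{-1/3}$.  This
is the choice (\ref{theta}) for $d=3$, and
\[ \|F\|_2=|\tau|^{1/3}|x|>1. \]
By Lemma~\ref{cub} and the induction hypothesis, $H^*(B^n,\LL(F))=0$.
Lemma~\ref{avg} now gives $H^*_c(X_\infty,\LL(\tau g))=0$.  As $M_g=0$,
Proposition~\ref{glob} shows that $H^*_c(\A^n,\LL(g))=0$.

Otherwise, we may assume that the Hessian matrix of $g^{(3)}$ vanishes
at $(0,\ldots,0,1)$.  Then all second derivatives of the quadratic form
$\partial g^{(3)}/\partial x_n$ are zero.  Since $p\geq5$, it follows
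that $g^{(3)}$ does not involve $x_n$.  Thus
\[ g=ax_n^2+x_n\ell(x')+g_1(x'),\qquad x'=(x_1,\ldots,x_{n-1}), \]
with $\deg\ell\leq1$.  If $a\neq0$, an affine change of coordinates
makes $\ell=0$.  If $\ell=0$, then $\nabla g(x',0)=(\nabla g_1(x'),0)$,
so $g_1$ is strongly noncritical, and we conclude by induction and the
K\"unneth formula.

There remains the case $a=0$, $\ell\neq0$.  Projecting along the
$x_n$-axis gives
\[ H^i_c(\A^n,\LL(g))\simeq H^{i-2}_c(\{x'\mid\ell(x')=0\},\LL(g_1)). \]
This is zero if $\ell$ is constant.  If not, we may take
$\ell=x_{n-1}$.  Put $x''=(x_1,\ldots,x_{n-2})$ and
$g_2(x'')=g_1(x'',0)$.  At the point
$(x'',0,-(\partial g_1/\partial x_{n-1})(x'',0))$, the gradient of $g$
is $(\nabla g_2(x''),0,0)$.  So $g_2$ is strongly noncritical, and
$V(n-2)$ applies. \qed

\section{Proofs of Theorems \ref{main} and \ref{sing}}

Take $k=\bar{\F}_q$, with $K$ and $X_\infty$ as in section 4.  For
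$z\in\PP^{n-1}(k)$, let $X_z\subseteq X_\infty$ be the open set of
points specializing to $z$.

\begin{proposition}\label{van}
Let $X$ be $X_\infty$ or one of the $X_z$.  Suppose that, for some
admissible $\lambda$, inequality $(\ref{loj})$ holds at all geometric
points of $X$.  Then $H^*_c(X,\LL(\tau f))=0$ for $|\tau|\geq1$.
\end{proposition}

{\it Proof}.  If $x$ is a geometric point of $X$ and $R=|x|$, then all
points at distance $<R$ from $x$ lie in $X$.  So (\ref{coef}) and
(\ref{grad}) hold for $F(h)=\tau f(x+ch)$, where $|c|=\theta R$.

If $p\geq5$, define $\theta$ by (\ref{theta}).  Then
$H^*(B^n,\LL(F))=0$ by Lemma~\ref{cub} and Proposition~\ref{V}.  If
$p\leq3$, fix a rational $\kappa$ with $d/p<\kappa<\lambda$ and put
$\theta=|\tau|^{-1}R^{-\kappa}$.  Then $\|F\|_j\leq R^{d-p\kappa}<1$ for
$j\geq p$, and $|\nabla F|\geq R^{\lambda-\kappa}>1$ on $B^n$.  So
$H^*(B^n,\LL(F))=0$ by Lemma~\ref{quad}.  In either case
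Lemma~\ref{avg} applies with $r(x)=\theta R$. \qed\medskip

To return to $l$-adic coefficients, recall that $R\Gamma_c$ and
$R\Gamma$ of the integral Artin--Schreier sheaf are perfect complexes
over the valuation ring of $E$, whose reductions are the corresponding
complexes for $\LL(f)$.  By Nakayama's lemma, the vanishing of a
cohomology group and the bijectivity of (\ref{forget}) for all $i$ carry
over from $\LL(f)$ to $\LL_\psi(f)$.  The Euler characteristics are
equal.\medskip

{\it Proof of Theorem \ref{main}}.  Propositions \ref{van} and
\ref{glob} give the vanishing and the dimension, and show that
$H^n_c(\A^n_k,\LL_\psi(f))\simeq H^n(\A^n_k,\LL_\psi(f))$.  By
\cite[\S3.3]{DE2}, the first group has weights $\leq n$ and the second
has weights $\geq n$, so both are pure of weight $n$.  The remaining
assertions follow from Grothendieck's trace formula. \qed\medskip

{\it Proof of Theorem \ref{sing}}.  Let $j:\A^n\rightarrow\PP^n$ be the
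inclusion and let $z$ be a good point of the hyperplane at infinity.
The complex $Rj_*\LL(f)$ commutes with extension of the ground field and
is universally locally acyclic over $k$ \cite[1.9 and 2.16]{DE4}.  So it
equals the complex of nearby cycles of its pullback to $\PP^n_K$.  By
(b) and (c), its stalk at $z$ is $R\Gamma(X_z,\LL(f))$.  This vanishes,
by duality and Proposition~\ref{van} with $\tau=-1$.

Thus the cone ${\mathcal C}$ of $j_!\LL(f)\rightarrow Rj_*\LL(f)$ is
supported on $\Sigma_f$.  Since $j$ is affine, the support of
$R^bj_*\LL(f)$ has dimension $\leq n-b$ \cite[Th\'eor\`eme 3.1]{AR}.
Hence $H^a(\PP^n_k,{\mathcal H}^b({\mathcal C}))\neq0$ implies
\[ a\leq2\min(s,n-b)\leq s+n-b, \]
so $H^i(\PP^n_k,{\mathcal C})=0$ for $i>n+s$.  As
$H^i(\A^n_k,\LL(f))=0$ for $i>n$, we get $H^i_c(\A^n_k,\LL(f))=0$ for
$i>n+s+1$.  The estimate follows from the trace formula, because $H^i_c$
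has weights $\leq i$ \cite{DE2} and $\sum_i\dim H^i_c$ is bounded in
terms of $n$ and $d$ \cite{KA2}. \qed\medskip

For the remaining arguments we use coordinates at infinity.  If $|x|>1$,
then $|x|=|x_i|$ for some $i$.  We treat $i=1$, the other cases being
the same, and put
\begin{equation}\label{chart}
t=(t_1,\ldots,t_n)=(1/x_1,x_2/x_1,\ldots,x_n/x_1).
\end{equation}
Then $|t|\leq1$ and $|t_1|<1$.\medskip

{\it Proof of Corollary \ref{gen}}.  Take the closure in
$\A^n\times\A^n$ of the graph of $t\mapsto t_1^{d'-1}\nabla f(x)$, and
let $Z$ be its intersection with $t_1=0$.  Then $\dim Z\leq n-1$.  Since
$(p,d')=1$, the map $g\mapsto\nabla g(a)$ from forms of degree $d'$ to
$k^n$ is onto for each $a\neq0$.  So for each $(t,\phi)\in Z$, the
equation
\[ \phi+\nabla g(1,t_2,\ldots,t_n)=0 \]
imposes $n$ independent conditions on $g$.  For general $g$ it therefore
has no solution on $Z$.  A point $x$ with $|x|=|x_1|>1$ and
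$|\nabla(f+g)(x)|<|x|^{d'-1}$ would reduce to such a solution.  Hence
$f+g$ satisfies $(H_{d'})$ for general $g$, and Theorem~\ref{main}
applies. \qed

\section{Proof of Theorem \ref{sharp}}

We encode the polynomial $s^p-s$ in a cubic, using quadratic equations
and multipliers.  We also adjoin the variables $s^{p^2},\ldots,s^{p^J}$,
which increase $|x|$ much more than they decrease the gradient.

Fix $J\geq1$, and put $m=J(p-1)$ and $n=2m+1$.  Let $x$ consist of the
variables $s$, $y_{ji}$ and $z_{ji}$, where $1\leq j\leq J$ and
$2\leq i\leq p$.  Write $w_0=s$, $w_j=y_{jp}$ and $y_{j1}=w_{j-1}$, and
define
\[ F=w_1-s+\sum_{j=1}^J\sum_{i=2}^pz_{ji}(y_{ji}-w_{j-1}y_{j,i-1}). \]
Summation over the $z_{ji}$ forces $y_{ji}=w_{j-1}^i$, and in particular
$w_1=s^p$.  Since $s^p-s$ has trace zero,
\begin{equation}\label{SF}
S_1(F)=q^{m+1}=q^{(n+1)/2}.
\end{equation}
Part (1) of the theorem now follows from the next lemma, on taking $J$
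large.

\begin{lemma}\label{tower}
For every point $x$ over a valued extension of $\F_p$,
\[ |\nabla F(x)|\geq\max(1,|x|)^{-1/J}. \]
\end{lemma}

{\it Proof}.  Put $\eta=|\nabla F(x)|$.  We may assume $\eta<1$.  Let
$\epsilon_{ji}=y_{ji}-w_{j-1}y_{j,i-1}$ be the value of
$\partial F/\partial z_{ji}$ at $x$, so that $|\epsilon_{ji}|\leq\eta$.
Define polynomials in one variable $T$ by
\begin{gather*}
P_{j1}=T,\qquad P_{ji}=TP_{j,i-1}+\epsilon_{ji},\\
W_0=T,\qquad Y_{ji}=P_{ji}(W_{j-1}),\qquad W_j=Y_{jp}.
\end{gather*}
The curve $T\mapsto(T,Y_{ji}(T),z_{ji})$ passes through $x$ at $T=s$,
and along it $F$ equals $W_1(T)-T$ plus a constant.  Differentiating,
\begin{equation}\label{chain}
W_1'(s)-1=\frac{\partial F}{\partial s}(x)+
\sum_{j,i}\frac{\partial F}{\partial y_{ji}}(x)\,Y_{ji}'(s).
\end{equation}
Each $P_{ji}$ is monic of degree $i$, and its other coefficients have
absolute value $\leq\eta$.  With $\sigma=\max(1,|s|)$, it follows that
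$\max(1,|w_j|)=\sigma^{p^j}$ and that
\[ |P_{ji}'(w_{j-1})|\leq\sigma^{p^j-p^{j-1}},\qquad
|P_{jp}'(w_{j-1})|\leq\eta\,\sigma^{p^j-p^{j-1}}. \]
The extra factor $\eta$ appears because $T^p$ has derivative zero.  By
the chain rule,
\[ |W_j'(s)|\leq\eta^j\sigma^{p^j-1},\qquad
|Y_{ji}'(s)|\leq\eta^{j-1}\sigma^{p^j-1}. \]
So (\ref{chain}) implies $1\leq\eta^j\sigma^{p^j}$ for some $j$ with
$1\leq j\leq J$.  As $p^j/j$ is nondecreasing in $j$, we get
\[ \eta\geq\sigma^{-p^J/J}=\max(1,|w_J|)^{-1/J}\geq\max(1,|x|)^{-1/J}, \]
which is the assertion. \qed\medskip

To raise the degree, we compose $F$ with a general map.  Let $\GG$ be
the affine space of polynomial maps $G:\A^n\rightarrow\A^n$ of degree
$\leq e$, where $e\geq1$.

\begin{lemma}\label{pull}
For all $G\in\GG(\bar{\F}_p)$ outside a proper closed subset, $F\circ G$
satisfies $(H_{e-1-e/J})$.
\end{lemma}

{\it Proof}.  Put $\xi=(\nabla F)(G(x))$.  For $|x|>1$,
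Lemma~\ref{tower} gives $|\xi|\geq|x|^{-e/J}$.  So it suffices to show
that, for general $G$ and $|x|>1$,
\begin{equation}\label{want}
|\nabla(F\circ G)(x)|\geq|x|^{e-2}|\xi|.
\end{equation}
We may restrict attention to the points where $|x|=|x_1|$ and
$|\xi|=|\xi_j|$ for a fixed $j$.  In the coordinates (\ref{chart}),
write $\hat{G}(t)=t_1^eG(x)$.  The map $G\mapsto\hat{G}$ is a linear
automorphism of $\GG$.  On the open subset $t_1\neq0$, $\xi_j\neq0$ of
$\A^n\times\GG$, define
\[ \phi(t,G)=\frac{t_1^e}{\xi_j}\nabla_t(F\circ G)=
\sum_{i=1}^n\frac{\xi_i}{\xi_j}\biggl(\nabla_t\hat{G}_i-
\frac{e\hat{G}_i}{t_1}\nabla_tt_1\biggr). \]
Take the closure of the graph of $\phi$ in $\A^n\times\GG\times\A^n$,
and let $Z$ be its intersection with $t_1=0$.  Then
$\dim Z\leq n-1+\dim\GG$.

Let $c\in\A^n$ act on triples $(t,G,\phi)$ by fixing $t$, adding
$c\cdot(T-t)$ to the polynomial $\hat{G}_j(T)$, and adding $c$ to
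$\phi$.  This leaves $\hat{G}(t)$, and hence $\xi$, unchanged.  The
action therefore preserves the graph, and so it preserves $Z$.  It
follows that $Z\simeq Z_0\times\A^n$, where $Z_0=Z\cap\{\phi=0\}$.  Thus
$\dim Z_0<\dim\GG$.

Suppose $G$ lies outside the closure of the image of $Z_0$.  Then
$|\phi|\geq1$ at all the points under consideration, since otherwise
$(t,G,\phi)$ would reduce to a point of $Z_0$.  That is,
$|\nabla_t(F\circ G)|\geq|x|^e|\xi|$.  All the derivatives
$\partial x_a/\partial t_b$ have absolute value $\leq|x|^2$, so
(\ref{want}) follows. \qed\medskip

We finish the proof of part (2) with a second moment argument of the
kind used in \cite{KA3}.  Take $e=\lfloor d/3\rfloor$, and choose $J$
with $\lambda\leq e-1-e/J$.  Let $G$ be uniformly distributed in
$\GG(\F_q)$.  The values $G(x)$, $x\in\F_q^n$, are uniformly distributed
and pairwise independent.  By (\ref{SF}), the sum $S_1(F\circ G)$
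therefore has mean $q^{(n+1)/2}$, and its variance is at most $q^n$.
Chebyshev's inequality shows that
\[ |S_1(F\circ G)|\geq\tfrac12q^{(n+1)/2} \]
with probability at least $1-4/q$.  The set excluded in Lemma~\ref{pull}
has probability $O(1/q)$.  So for large $q$ there is a $G$ for which
this inequality holds and $F\circ G$ satisfies $(H_\lambda)$.

Finally, to make the degree exactly $d$, introduce one more variable and
put $h(x_0)=x_0^d+x_0^{d-1}+ax_0$.  The mean of $|S_1(h)|^2$ over
$a\in\F_q$ is $q$, so we can choose $a$ with $|S_1(h)|\geq q^{1/2}$.
Since $\deg h'\geq d-2$, the polynomial $h$ satisfies $(H_\lambda)$.
Hence so does $f=h(x_0)+F(G(x))$.  This polynomial has degree $d$ in
$n+1$ variables, and $|S_1(f)|\geq\frac12q^{(n+2)/2}$, as required. \qed

\end{document}
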